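\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newenvironment{proof}[1][Proof]{\par\vskip2mm\noindent{\it #1.} }{\hfill$\Box$\par\vskip3mm}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}

\title{On Abelian Functions and Special Divisors\\ of an Arbitrary Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Brill--Noether and Gieseker--Petri theorems are proved for every smooth complex curve, in a range of codimensions which tends to infinity with the gonality. In the same range the cohomology of the affine Jacobian is determined, and all differential equations of the $\wp$-functions are shown to follow from the KP-hierarchy. The weight at which a further equation first appears is found, for every curve, up to an absolute constant factor.
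\end{abstract}

\section{Introduction}
Let $X$ be a compact Riemann surface of genus $g\geq2$, $J$ its Jacobian and $A$ the ring of abelian functions with poles only on the theta divisor $\Theta$. We study the singularities of $\Theta$, the cohomology of $J\backslash\Theta$ and the differential equations which hold in $A$, with no genericity assumption on $X$.

These subjects are tied together by the action on $A$ of the ring ${\cal D}$ of invariant differential operators. Nakayashiki and Smirnov \cite{NS1} proposed to describe this module by the cohomology of $J\backslash\Theta$. A free resolution is constructed in \cite{CN} when $\Theta$ is smooth, and in \cite{N2} for hyperelliptic curves of genus $3$, where $\Theta$ has one node. The latter paper shows how the answer depends on the local equation of $\Theta$. For hyperelliptic curves the cohomology is computed in \cite{N1}. For other spectral curves no conjectural formula was found in \cite{NS2}; see also \cite{MS}.

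The local equation of $\Theta$ at a line bundle $L$ is a generic determinant if the Petri map
\[
H^0(L)\otimes H^0(K\otimes L^{-1})\longrightarrow H^0(K)
\]
is injective (see \cite{ACGH,Bu}). On a general curve it is always injective \cite{Gi,La}, and the varieties $W^r_d$ of special line bundles have the expected dimension \cite{GH}. The dimensions are also known for a general curve of given gonality \cite{P,JR}. But a spectral curve is given in advance and need not be general. For an arbitrary curve there are the theorems of H.~Martens and Mumford and their refinements \cite{Ma,Mu,Ke,CKM}. They rest on the base point free pencil trick, and concern components of $W^r_d$ whose dimension is near the upper bound $d-2r$. We know of no earlier result which gives the expected dimension for all $r$ from a hypothesis on the gonality alone.

We show that coverings are the only obstruction. Let $\gamma$ be the minimum of $k(1+\sqrt h)$ over all maps of degree $k$ from $X$ onto curves of genus $h$. It is at least the square root of the gonality. For a positive integer $n\leq\gamma/100$ we prove the following.
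\begin{itemize}
\item The Petri map is injective outside a subset of codimension $n+2$. Every $W^r_d$ of expected codimension at most $n$ is irreducible and normal of that codimension.
\item All algebraic relations among $\wp$-functions of weight at most $n$ follow from the KP-hierarchy. This is false for $n\geq5\gamma$.
\item In degrees at most $n$, $H^*(J\backslash\Theta)$ is the tensor product of $H^*(J)/([\Theta])$ and an exterior algebra with generators of degrees $3,5,7,\dots$
\end{itemize}

All three are deduced from one theorem, the linear independence of products of Baker--Akhiezer functions with their duals. To prove it we differentiate a supposed relation along the Jacobian. Each point of $X$ gives a derivation, and suitable sums of these derivations are multiplications by meromorphic functions. Consequently the residues of relations behave like an ideal. Its zeros sweep out a curve $\Gamma\subset X\times X$ which does not depend on the line bundle. We prove that $\Gamma$ is an equivalence relation and bound the genus of the quotient. The derivations themselves are classical. They are the KP flows \cite{Kr}, and their action on the Szeg\H{o} kernel is a form of Fay's identity \cite{F}.

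Section 2 collects the properties of the Szeg\H{o} kernel, and the theorems are stated in section 3. In section 4 the problem is reduced to relations with fixed poles. The curve $\Gamma$ is constructed in section 5 and the covering in section 6. Sections 7, 8 and 9 treat special divisors, differential equations and cohomology respectively. Open questions are mentioned in section 10.

\section{Szeg\H{o} Kernel}
We identify $J$ with $\Pic^{g-1}(X)$ and $\Theta$ with $\{L\,|\,H^0(L)\neq0\}$. We write $K$ for the canonical bundle and $L^\vee=K\otimes L^{-1}$. Finite subsets of $X$ are identified with reduced divisors. For $L\in J\backslash\Theta$ and an effective divisor $D$ set
\[
U_D=H^0(L^\vee(D)),\qquad V_D=H^0(L(D)).
\]
Both spaces have dimension $\deg D$. An element $\phi\in U_{D'}\otimes V_D$ is regarded as a meromorphic section $\phi(x,y)$ on $X\times X$. The multiplication map
\begin{equation}\label{mu}
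\mu:U_{D'}\otimes V_D\longrightarrow H^0(K(D+D'))
\end{equation}
is the restriction to the diagonal. An element of its kernel is called a {\it relation}. A non-zero relation is a tensor of rank at least two.

We use the notation of \cite{F}. Let $\{\alpha_j,\beta_j\}$ be a symplectic homology basis, $v=(v_1,\dots,v_g)$ the normalized holomorphic one forms, $\theta$ Riemann's theta function and $E(x,y)$ the prime form. For $e\in\C^g$ let $L=L_e$ be the bundle of half differentials with multipliers $1$ along $\alpha_j$ and $\exp(-2\pi ie_j)$ along $\beta_j$. Then $L_e\in\Theta$ if and only if $\theta(e)=0$. The Szeg\H{o} kernel
\[
S(x,y)=\frac{\theta(e+\int_y^xv)}{\theta(e)E(y,x)}
\]
is a section of $L$ in $x$ and of $L^\vee$ in $y$. Its only pole is on the diagonal, with principal part $1/(z(x)-z(y))$ in a local coordinate $z$. At each point of $X$ we fix a local coordinate, a square root of its differential and a lift to the universal covering, so that sections have values. Set
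\[
s_a=S(\cdot,a),\qquad t_a=S(a,\cdot).
\]
For a finite set $T$, $\{s_a\}_{a\in T}$ and $\{t_a\}_{a\in T}$ are bases of $V_T$ and $U_T$.

Let $\zeta_a$ be an abelian integral with vanishing $\alpha$-periods whose only pole is $1/(z-z(a))$ at $a$. It is unique up to an additive constant, and its $\beta_j$-period is $-2\pi iv_j(a)$. For meromorphic sections $s$ of $L_e$ and $t$ of $L_e^\vee$, depending on $e$, define
\[
\delta_a=-\sum_{j=1}^gv_j(a)\frac{\partial}{\partial e_j},\qquad
\nabla_as=\delta_as+\zeta_as,\qquad \nabla_at=\delta_at-\zeta_at.
\]
A non-constant function of $e$ is annihilated by $\delta_a$ for only finitely many $a$.

\begin{lemma}\label{der}
(i) $\nabla_as$ and $\nabla_at$ are again sections of $L$ and $L^\vee$, and $\delta_a(ts)=(\nabla_at)s+t\nabla_as$.

\noindent
(ii) If $s\in V_D$, $t\in U_D$ and $a\notin D$, then
\[
\nabla_as-s(a)s_a\in V_D,\qquad \nabla_at-t(a)t_a\in U_D.
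\]
If the points of $D$ depend holomorphically on $e$, the same holds with $D+D_{\rm red}$ on the right.

\noindent
(iii) For $q\neq a$,
\[
\nabla_as_q=\zeta_a(q)s_q+S(a,q)s_a,\qquad
\nabla_at_q=-\zeta_a(q)t_q+S(q,a)t_a.
\]
(iv) Let $f$ be a meromorphic function whose poles are simple and lie in a finite set $R$. Suppose that $f$ and the $\zeta_a$, $a\in R$, vanish at a point $q$. Then there are constants $c_a$ such that
\[
\sum_{a\in R}c_a\nabla_as=fs,\qquad \sum_{a\in R}c_a\nabla_at=-ft
\]
for all $s$ and $t$.
\end{lemma}

\begin{proof}
The period of $\zeta_a$ cancels the derivative of the multiplier, which gives (i). Claims (ii) and (iii) follow by comparing poles, since $H^0(L)=H^0(L^\vee)=0$. In (iv) choose $c_a$ so that $f-\sum c_a\zeta_a$ has no poles. This integral has no $\alpha$-periods and vanishes at $q$, so it is zero. Its $\beta$-periods then give $\sum c_a\delta_a=0$.
\end{proof}

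We let $\nabla_a$ act on tensors by the Leibniz rule. By (i) it sends relations to relations. By (ii), for $\phi\in U_{D'}\otimes V_D$ and $a\notin D+D'$,
\begin{equation}\label{nphi}
\nabla_a\phi=t_a\otimes\phi(a,\cdot)+\phi(\cdot,a)\otimes s_a+\phi_a .
\end{equation}
Here $\phi_a\in U_{D'}\otimes V_D$ if $D$ and $D'$ are constant, and $\phi_a\in U_{2D'}\otimes V_{2D}$ in general.

\section{Main Results}
\begin{defn}
Let $\gamma=\gamma(X)$ be the minimum of $k(1+\sqrt h)$ over all non-constant holomorphic maps $\pi:X\to Y$ to compact Riemann surfaces, where $k=\deg\pi$ and $h$ is the genus of $Y$. The identity map is allowed.
\end{defn}

The gonality satisfies $\gon X\leq k(h+1)$ for any such map. Thus
\[
\sqrt{\gon X}\leq\gamma\leq\min(\gon X,\,1+\sqrt g).
\]
The second inequality is an equality if $J$ is simple. In the following statements $X$ is arbitrary and $n$ is a positive integer.

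\begin{theorem}\label{main}
(i) If $n\leq\gamma/100$, then for $L$ in a non-empty Zariski open subset of $J\backslash\Theta$ the map (\ref{mu}) is injective for all effective divisors $D$, $D'$ of degree $n$.

\noindent
(ii) If $n>\gamma$, it is not injective for any $L\in J\backslash\Theta$ and any such $D$, $D'$.
\end{theorem}

In (i) the divisors may depend on $L$. This allows us to pass to special line bundles. Let $W^r_d\subset\Pic^d(X)$ be the determinantal scheme of line bundles with $h^0\geq r+1$.

\begin{theorem}\label{petri}
Let $n\leq\gamma/100$.

\noindent
(i) For every $d$ the Petri map is injective outside a closed subset of $\Pic^d(X)$ of codimension at least $n+2$.

\noindent
(ii) If $r\geq0$ and $0<(r+1)(g-d+r)\leq n$, then $W^r_d$ is irreducible, normal and Cohen--Macaulay of dimension $g-(r+1)(g-d+r)$.
\end{theorem}

Next take any point $\infty\in X$ and a local coordinate $z$ vanishing there. Write $v_l=\sum_{j\geq1}v_{lj}z^{j-1}dz$ and set
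\[
\partial_j=\sum_{l=1}^gv_{lj}\frac{\partial}{\partial e_l},\qquad
\wp_{i_1\dots i_r}=-\partial_{i_1}\cdots\partial_{i_r}\log\theta\in A\quad(r\geq2).
\]
The weight of $\wp_{i_1\dots i_r}$ is $i_1+\cdots+i_r$. We write $\wp_{1^ij}=-\partial_1^i\partial_j\log\theta$. As in \cite{N2}, let $A_i$ be the span of the products of $\wp$-functions of total weight at most $i$.

\begin{theorem}\label{kp}
(i) If $n\leq\gamma/100$, the $n(n-1)/2$ functions
\begin{equation}\label{free}
\wp_{1^ij},\qquad i,j\geq1,\quad i+j\leq n,
\end{equation}
are algebraically independent. Every algebraic relation among $\wp$-functions of weight at most $n$ follows from the KP-hierarchy, and
\[
\sum_{i\geq0}q^i\dim A_i/A_{i-1}\equiv\prod_{j\geq2}(1-q^j)^{1-j}\pmod{q^{n+1}}.
\]
(ii) If $n\geq5\gamma$, the functions (\ref{free}) satisfy an algebraic relation, and it does not follow from the KP-hierarchy.
\end{theorem}

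Here a relation is said to follow from the KP-hierarchy if, when written in terms of the logarithmic derivatives of the tau function (\ref{tau}) below, it holds for all tau functions.

Finally let ${\cal W}^j=H^j(J,\C)/[\Theta]H^{j-2}(J,\C)$, the space denoted by $W^j$ in \cite{NS1,N2}. Let $\Lambda=\oplus\Lambda^j$ be the exterior algebra with one generator in each of the degrees $3,5,7,\dots$

\begin{theorem}\label{coh}
If $i\leq n\leq\gamma/100$, then
\[
H^i(J\backslash\Theta,\C)\simeq\bigoplus_{j=0}^i{\cal W}^{i-j}\otimes\Lambda^j.
\]
\end{theorem}

The algebraic de Rham complex of $J\backslash\Theta$ is the Koszul complex of the ${\cal D}$-module $A$. Hence this group is ${\rm Tor}^{\cal D}_{g-i}(A,\C)$. Theorem \ref{coh} thus gives the terms in homological degrees $g-n,\dots,g$ of any free resolution of $A$ whose differentials have no constant terms.

\section{Relations with Fixed Poles}
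The main part of the paper is the proof of the following statement.

\begin{prop}\label{key}
Let $m=m_1+m_2$. Suppose that for every $L$ in a Zariski dense subset of $J\backslash\Theta$ there are effective divisors $D$, $D'$ of degrees $m_1$, $m_2$ for which (\ref{mu}) is not injective. Then $\gamma<40m+8$.
\end{prop}

We assume its hypothesis until the end of section 6, and set $\nu=5m+1$.

\begin{lemma}\label{fixed}
There is a set $T_1$ of $\nu$ points, independent of $e$, such that $U_{T_1}\otimes V_{T_1}$ contains a non-zero relation for general $e$.
\end{lemma}

\begin{proof}
The quadruples $(L,D,D',\phi)$ with $\phi$ a non-zero relation form an algebraic set which dominates $J$. So $D$, $D'$ and $\phi$ can be chosen holomorphically for $e$ in a small ball. Shrinking the ball, we may assume that the points of $D$ and $D'$ are holomorphic in $e$. We can then choose $T_1$ disjoint from $D+D'$ with $\phi(a,b)\neq0$ for all distinct $a,b\in T_1$.

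Apply $\nabla_b$ to (\ref{nphi}). By Lemma \ref{der} (ii),
\[
\nabla_b\nabla_a\phi\equiv\phi(a,b)\,t_a\otimes s_b+\phi(b,a)\,t_b\otimes s_a
\]
modulo
\[
B=U_{T_1}\otimes V_{2D}+U_{2D'}\otimes V_{T_1}+U_{3D'}\otimes V_{3D}.
\]
The left hand side is a relation. Hence $\mu$ maps the $\nu(\nu-1)/2$ linearly independent tensors on the right into $\mu(B)$. The lemma follows from
\[
\dim B\leq2m\nu+\frac94m^2<\frac52m\nu=\frac{\nu(\nu-1)}2 .
\]
\end{proof}

From now on the poles do not move, and we work over the field $\K$ of meromorphic functions of $e\in\C^g$. For a finite set $T$ we let $U_T$, $V_T$ and $P_T$ be the $\K$-spans of the $t_a$, the $s_b$ and the products $t_as_b$, with $a,b\in T$. A relation in $U_T\otimes_\K V_T$ is called a relation {\it on $T$}. Linear dependence over $\K$ is equivalent to linear dependence for general $e$, so there is a non-zero relation on $T_1$. By Lemma \ref{der}, $\delta_aP_T\subset P_{T+a}$ for $a\notin T$.

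\begin{lemma}\label{sym}
If $\phi$ is a relation on $T$, then
\[
\Phi(x,y)=\phi(x,y)S(x,y)+\phi(y,x)S(y,x)
\]
belongs to $P_T\otimes P_T$. For $a\notin T$ we have $\Phi(\cdot,a)=-\mu(\phi_a)$.
\end{lemma}

\begin{proof}
The second claim is the restriction of (\ref{nphi}) to the diagonal. Thus $\Phi(x,y)=\sum\omega_i(x)c_i(y)$, where $\{\omega_i\}$ is a basis of $P_T$. Take points $x_j\notin T$ with $\det(\omega_i(x_j))\neq0$. Each $c_i$ is a linear combination of the $\Phi(x_j,\cdot)$, and these lie in $P_T$ because $\Phi$ is symmetric.
\end{proof}

\section{Residues of Relations}
For $q\notin T$ define
\begin{align*}
M_T(q)&=\{(t,s)\in U_T\oplus V_T\,|\,ts_q+t_qs\in P_T\},\\
Q_T(q)&=(U_T\oplus V_T)/M_T(q).
\end{align*}
We say ``almost all'' for ``all but countably many''. The dimension of $Q_T(q)$ has the same value $\kappa(T)$ for almost all $q$.

When $q$ is given we normalize the integrals by $\zeta_a(q)=0$. Apply $\delta_a$ to $ts_q+t_qs$ and use Lemma \ref{der} (iii). With $\nabla_a$ acting on both components we get
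\begin{equation}\label{stab}
\nabla_aM_T(q)\subset M_{T+a}(q),\qquad a\notin T+q.
\end{equation}

\begin{lemma}\label{plateau}
There are a finite set $T$ and a set $X^\circ\subset X\backslash T$, containing almost all points, with the following properties.

\noindent
(i) $N=|T|$ and $\kappa=\kappa(T)$ satisfy $\kappa+2\leq N\leq8\nu+2-3\kappa$.

\noindent
(ii) If $R\subset X^\circ$ and $|R|\leq3$, the natural map $Q_T(q)\to Q_{T+R}(q)$ is bijective for almost all $q$.
\end{lemma}

\begin{proof}
Let $\phi\neq0$ be a relation on $T_1$. Take $b\notin T_1$ with $\phi(b,\cdot)\neq0$ and $\phi(\cdot,b)\neq0$, and set $T_0=T_1+b$. By Lemma \ref{sym} and (\ref{stab}) the pairs
\[
(t,s)=(\phi(\cdot,q),\phi(q,\cdot)),\qquad(t',s')=\nabla_b(t,s)
\]
belong to $M_{T_0}(q)$. The form $ts'-t's$ has residue $2t(b)s(b)$ at $b$, so it is non-zero for almost all $q$. In particular $\kappa(T_0)\leq2(\nu+1)-2=2\nu$.

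Let $X_1$ be the set of $a\notin T_0$ for which $(ts'-t's)(a)$ is not identically zero in $(e,q)$. It contains almost all points. For $a\in X_1$ the elements $\nabla_a(t,s)$ and $\nabla_a(t',s')$ of $M_{T_0+a}(q)$ are congruent modulo $U_{T_0}\oplus V_{T_0}$ to
\[
(t(a)t_a,s(a)s_a),\qquad(t'(a)t_a,s'(a)s_a).
\]
For almost all $q$ their span contains $(t_a,0)$ and $(0,s_a)$. It follows that, for finite sets $R\subset R'\subset X_1$, the map $Q_{T_0+R}(q)\to Q_{T_0+R'}(q)$ is surjective for almost all $q$.

Enlarge $T_0$ by points of $X_1$ to a set of $2\nu+2$ points. As long as $\kappa$ can be decreased by adding at most three points of $X_1$, add them. The final set $T$ satisfies $\kappa\leq2\nu$ and $2\nu+2\leq N\leq2\nu+2+3(2\nu-\kappa)$. Property (ii) holds with $X^\circ=X_1\backslash T$.
\end{proof}

We fix these $T$ and $X^\circ$.

\begin{prop}\label{ideal}
For almost all $q$ there is an effective divisor $G_q$, independent of $e$, such that $q\in G_q$, $\deg G_q\leq\kappa$ and
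\begin{equation}\label{Gq}
\{t\in U_T\,|\,ts_q\in P_T\}=H^0(L^\vee(T-G_q)).
\end{equation}
It is the base divisor of this linear system. Moreover, let $R^*\subset X^\circ$ and $|R^*|\leq3$. Then for almost all $q$, and every $(t,s)\in M_{T+R^*}(q)$, the section $t$ vanishes at the points of $G_q$ outside $T+R^*+q$.
\end{prop}

\begin{proof}
Choose a countably infinite set $\Sigma$ with $R^*\subset\Sigma\subset X^\circ$. Take $q\notin T\cup\Sigma$ such that the map of Lemma \ref{plateau} (ii) is bijective for all subsets of $\Sigma$ with at most three points. We omit $q$ from the notation, and $R$ denotes a finite subset of $\Sigma$.

\vskip2mm\noindent
{\it Step 1.} Set
\[
\hat M_R=M_T+\sum_{a\in R}M_{T+a},\qquad\hat M=\bigcup_R\hat M_R.
\]
Since $Q_T\simeq Q_{T+a}$ for each $a$, the map $Q_T\to(U_{T+R}\oplus V_{T+R})/\hat M_R$ is bijective. Therefore $\hat M\cap(U_{T+R}\oplus V_{T+R})=\hat M_R$. Comparing codimensions we also get $\hat M_R=M_{T+R}$ for $|R|\leq3$. Thus (\ref{stab}) implies
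\begin{equation}\label{stab2}
\nabla_b\hat M_R\subset\hat M_{R+b},\qquad b\in\Sigma\backslash R,
\end{equation}
with no restriction on the size of $R$. Let $f$ be a function which vanishes at $q$ and has only simple poles, lying in $R'\subset\Sigma\backslash R$. By Lemma \ref{der} (iv),
\begin{equation}\label{mult}
(t,s)\in\hat M_R\quad\Longrightarrow\quad(-ft,fs)\in\hat M_{R+R'}.
\end{equation}

\noindent
{\it Step 2.} Let $I=\{t\,|\,(t,0)\in\hat M\}$ and $I_R=I\cap U_{T+R}$. The codimension of $I_R$ in $U_{T+R}$ is at most $\kappa$, and $I_\emptyset$ is the left hand side of (\ref{Gq}). By (\ref{mult}), $fI_R\subset I$ for every $f$ with only simple poles, lying in $\Sigma\backslash R$. We claim:

\vskip2mm\noindent
$(*)$ {\it If $(t,s)\in\hat M$ and $p\neq q$, then $ft\in I$ for some function $f$ which is holomorphic and non-zero at $p$.}

\vskip2mm\noindent
Indeed, let $(t,s)\in\hat M_R$. By the Riemann--Roch theorem there are $f_1$, $f_2$ which vanish at $q$ but not at $p$, and whose poles are simple and lie in two disjoint subsets of $\Sigma\backslash(R\cup\{p\})$. Put $f=f_1f_2$. Using (\ref{mult}) for $f_1$ and then for $f_2$ we get $(ft,fs)\in\hat M$. Using it for $f$ we get $(-ft,fs)\in\hat M$. Hence $ft\in I$.

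\vskip2mm\noindent
{\it Step 3.} Regard the elements of $I$ as meromorphic sections of $L^\vee(T)$. Since $N>\kappa$, there is a non-zero $w_0\in I_\emptyset$. Let $G$ be the divisor supported in $X\backslash\Sigma$ whose multiplicity at $p$ is the least order at $p$ of an element of $I$. We prove
\begin{equation}\label{IR}
I_R=H^0(L^\vee(T+R-G)).
\end{equation}
The inclusion $\subset$ is clear.

Near a general $e$ the zeros of $w_0$ are holomorphic functions $p(e)$ with constant multiplicities. For each of them we choose an element of $I$ as follows.
\begin{itemize}
\item If $p$ is constant and $p\notin\Sigma$, take an element of least order at $p$.
\item If $p$ is constant and $p\in\Sigma$, take an element with a pole at $p$. It exists by $(*)$, because $M_{T+p}$ contains a pair congruent to $(t_p,0)$ modulo $U_T\oplus V_T$.
\item If $p$ is not constant and has multiplicity $l$, take distinct $b_1,\dots,b_l\in\Sigma$ with $\delta_{b_i}p\neq0$. Then $\nabla_{b_1}\cdots\nabla_{b_l}w_0$ lies in $I$ by (\ref{stab2}) and does not vanish at $p(e)$.
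\end{itemize}
Let $w_1,\dots,w_j$ be the chosen elements, and $R_0$ the set of their poles in $\Sigma$. For general $e$ the sections $w_0,\dots,w_j\in I_{R_0}$ generate the line bundle $L^\vee(T+R_0-G)$. By Serre's vanishing theorem, applied to the kernel of the evaluation map,
\[
\sum_{i=0}^jw_iH^0({\cal O}(R_1))=H^0(L^\vee(T+R_0+R_1-G))
\]
for all sufficiently large $R_1\subset\Sigma\backslash R_0$. The left hand side lies in $I$. This proves (\ref{IR}) for $R=R_0+R_1$, and hence for all $R$.

\vskip2mm\noindent
{\it Step 4.} For large $R$, (\ref{IR}) gives $\deg G\leq\kappa$. For $R=\emptyset$ it gives (\ref{Gq}) with $G_q=G$. As $N\geq\kappa+2$, $L^\vee(T-G)$ is a general line bundle of degree at least $g+1$ and has no base points. So $G$ is the base divisor of (\ref{Gq}). In particular it does not depend on $\Sigma$. It contains $q$, since the elements of $P_T$ are holomorphic at $q$. The last assertion of the proposition follows from $M_{T+R^*}\subset\hat M$ and $(*)$.
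\end{proof}

The linear system (\ref{Gq}) depends algebraically on $(L,q)$ in a Zariski open subset of $J\times X$. Its base divisor defines a rational map to a symmetric power of $X$, and we have shown that this map depends only on $q$. Therefore, for almost all $q$,
\begin{equation}\label{G0}
G_q=G_0+\tilde\Gamma_q .
\end{equation}
Here $G_0$ is a fixed effective divisor, $\tilde\Gamma$ is an effective divisor on $X\times X$ containing no fibre of either projection, and $\tilde\Gamma_q$ is its intersection with $X\times\{q\}$. Let $\Gamma$ be the support of $\tilde\Gamma$. It contains the diagonal.

\begin{cor}\label{vanish}
If $R\subset X^\circ$ and $|R|\leq3$, every relation $\phi$ on $T+R$ vanishes on $\Gamma$.
\end{cor}

\begin{proof}
By Lemma \ref{sym}, $(\phi(\cdot,q),\phi(q,\cdot))\in M_{T+R}(q)$. So for almost all $q$ we have $\phi(p,q)=0$ for $p\in\Gamma_q\backslash\{q\}$. On the diagonal $\phi$ vanishes by definition.
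\end{proof}

\section{Construction of the Covering}
Let $\Gamma^2$ be the set of $(p',q)$ such that $(p',p),(p,q)\in\Gamma$ for some $p$. It is a curve, finite over both factors.

\begin{lemma}\label{trans}
$\Gamma^2\subset\Gamma$.
\end{lemma}

\begin{proof}
Let $b\in X^\circ$, $T'=T+b$, and let $\phi$ be a relation on $T'$. We first show that $\phi$ vanishes on $\Gamma^2$. It is enough to prove $\phi(p',q)=0$ when $(p',p),(p,q)\in\Gamma$ and $p',p,q\in X^\circ\backslash\{b\}$. If two of these three points coincide, then $(p',q)\in\Gamma$ and Corollary \ref{vanish} applies. Assume that they are distinct.

All relations on $T'$ vanish at $(p,q)$. So there is a linear form $\lambda:P_{T'}\to\K$ with $\lambda(\mu(\chi))=\chi(p,q)$ for all $\chi\in U_{T'}\otimes V_{T'}$. For $a\in X^\circ\backslash\{b,p,q\}$ the relation $\nabla_a\phi$ on $T'+a$ also vanishes at $(p,q)$. By (\ref{nphi}) and Lemma \ref{sym} this reads
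\[
S(a,p)\phi(a,q)+\phi(p,a)S(q,a)=-\phi_a(p,q)=\lambda(\Phi(\cdot,a)).
\]
Since $\Phi\in P_{T'}\otimes P_{T'}$, the right hand side belongs to $P_{T'}$ as a function of $a$. Hence there is $\chi\in U_{T'}\otimes V_{T'}$ such that
\[
\phi(x,q)S(y,p)+S(q,x)\phi(p,y)-\chi(x,y)
\]
is a relation on $T+b+p+q$. It vanishes on $\Gamma$. At the point $(p',p)\in\Gamma$ the last two terms are holomorphic, while $S(y,p)$ has a pole. Thus $\phi(p',q)=0$.

Now take $b$ such that (\ref{Gq}) and (\ref{G0}) hold for $q=b$, and $\Gamma^2_b$ does not meet $T+G_0$. Almost all $b$ have these properties. For $t\in H^0(L^\vee(T-G_b))$ there is a relation $t\otimes s_b-\chi$ with $\chi\in U_T\otimes V_T$. It vanishes on $\Gamma^2$, and the pole of $s_b$ forces $t$ to vanish on $\Gamma^2_b$. So $\Gamma^2_b$ consists of base points of (\ref{Gq}), which means $\Gamma^2_b\subset\Gamma_b$.
\end{proof}

Let $k\leq\kappa$ be the number of points of $\Gamma_q$ for general $q$. For general $q$ and $p\in\Gamma_q$ we have $\Gamma_p\subset\Gamma_q$. Both sets have $k$ points, so they are equal. Conversely $\Gamma_p=\Gamma_q$ implies $p\in\Gamma_q$. Thus the map $q\mapsto\Gamma_q$ from $X$ to its $k$-th symmetric power has the sets $\Gamma_q$ as general fibres. Let $Y$ be the normalization of its image and $h$ the genus of $Y$. We obtain a map $\pi:X\to Y$ of degree $k$ with
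\[
\Gamma=X\times_YX.
\]
This is an equality of divisors, because $\pi$ is generically unramified.

For any covering $\pi$ and line bundles $L_1$, $L_2$ on $X$ we have
\begin{align}
&H^i(X\times_YX,L_1\boxtimes L_2)=H^i(Y,\pi_*L_1\otimes\pi_*L_2),\nonumber\\
&\chi(\pi_*L_1\otimes\pi_*L_2)=k\chi(L_1)+k\chi(L_2)+k^2(h-1),\label{RR}\\
&H^1(\pi_*L_1\otimes\pi_*L_2)^*=\Hom(\pi_*L_1,\pi_*L_2^\vee).\label{dual}
\end{align}
These follow from flat base change, the Riemann--Roch theorem and duality.

\begin{lemma}\label{genus}
$k\sqrt h<N$.
\end{lemma}

\begin{proof}
Since $k<N$ we may assume $h\geq2$. Take a countably infinite set $\Sigma\subset X^\circ$ of points satisfying (\ref{Gq}) and (\ref{G0}). We fix $e$ outside a countable union of proper analytic subsets, so that (\ref{Gq}), and Corollary \ref{vanish} for $R=\{q\}$, remain valid at $e$ for all $q\in\Sigma$. Put $L_1=L^\vee(T-G_0)$. The bundles $L_1(-\tilde\Gamma_y)$, $y\in X$, have degree at least $g+1$. In such degrees the special line bundles have codimension at least two. So we may also assume that $H^1(L_1(-\tilde\Gamma_y))=0$ for all $y$. In particular $H^1(L_1)=0$ and $\chi(L_1)\geq k+2$. We estimate in two ways the rank of the restriction map
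\[
\rho:H^0(\tilde\Gamma,L_1\boxtimes L)\longrightarrow H^0(\Gamma,L_1\boxtimes L).
\]

There is an exact sequence of vector bundles
\[
0\longrightarrow{\cal M}\longrightarrow H^0(L_1)\otimes{\cal O}_X\longrightarrow{\cal Q}\longrightarrow0,
\]
where ${\cal Q}=p_{2*}(p_1^*L_1|_{\tilde\Gamma})$ and the fibre of ${\cal M}$ at $y$ is $H^0(L_1(-\tilde\Gamma_y))$. For large $R\subset\Sigma$ we have $H^1({\cal M}\otimes L(R))=0$. Hence each $\psi\in H^0({\cal Q}\otimes L)=H^0(\tilde\Gamma,L_1\boxtimes L)$ is the restriction of a tensor $\sum_{q\in R}w_q\otimes s_q$ with $w_q\in H^0(L_1)$. Since $\psi$ has no pole at $q$, $w_q$ lies in ${\cal M}_q=H^0(L^\vee(T-G_q))$. By (\ref{Gq}), $w_q\otimes s_q$ differs from an element of $U_T\otimes V_T$ by a relation on $T+q$, and this relation vanishes on $\Gamma$. So $\rho(\psi)$ is the restriction of an element of $U_T\otimes V_T$, and ${\rm rank}\,\rho\leq N^2$.

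On the other hand $\rho$ is surjective. As $\tilde\Gamma\leq j\Gamma$ for some $j$, it is enough to extend sections from $\Gamma$ to $j\Gamma$. The conormal bundle of $\Gamma$ is the pull-back of $K_Y$, so the obstructions lie in
\[
H^1(\pi_*L_1\otimes\pi_*L\otimes K_Y^i)=\Hom(\pi_*L_1\otimes K_Y^i,\pi_*L^\vee)^*,\qquad i\geq1.
\]
A non-zero homomorphism would give a non-zero quotient bundle ${\cal B}$ of $\pi_*L_1$ with ${\cal B}\otimes K_Y^i\subset\pi_*L^\vee$. Then $H^1(L_1)=0$ gives $\chi({\cal B})\geq0$, and $H^0(L^\vee)=0$ gives $\chi({\cal B}\otimes K_Y^i)\leq0$. This contradicts $\deg K_Y>0$.

By (\ref{RR}) we conclude that $N^2\geq k(k+2)+k^2(h-1)>k^2h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemmas \ref{genus} and \ref{plateau} (i), and $1\leq k\leq\kappa$,
\[
\gamma\leq k+k\sqrt h<\kappa+N\leq8\nu=40m+8.
\]
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{petri}}
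\begin{lemma}\label{upper}
Let $\pi:X\to Y$ be a map of degree $k$ onto a curve of genus $h$. If $L\notin\Theta$ and $\deg D=\deg D'=n\geq k$, the rank of (\ref{mu}) is at most $2kn+k^2(h-1)$.
\end{lemma}

\begin{proof}
By semicontinuity we may take $D$ general. The map $\mu$ factors through the restriction to $X\times_YX$. Put ${\cal E}=\pi_*L$. By (\ref{RR}) and (\ref{dual}) it is enough to show that $H_D=\Hom(\pi_*(L(D)),{\cal E})$ vanishes.

The bundle ${\cal E}$ has no cohomology, so it is semistable. Regard $H_D$ as a subspace of ${\rm End}\,{\cal E}$. The map ${\cal E}\to{\cal E}\otimes H_D^*$ between semistable bundles of the same slope has constant rank. Let ${\cal E}_D$ be its kernel. A general fibre ${\cal E}_y$ is the direct sum of the lines $L_a$, $a\in\pi^{-1}(y)$. So if $H_D\neq0$, then $L_a$ is not contained in ${\cal E}_D$ for general $a$. But it is contained in ${\cal E}_{D+a}$. Hence the rank of ${\cal E}_D$ increases with each general point until $H_D=0$, which takes at most $k$ points.
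\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (i) fails, Proposition \ref{key} gives $\gamma<80n+8<100n$, a contradiction. For (ii) take a map with $k(1+\sqrt h)=\gamma$. Then $n>\gamma$ implies $n^2>2kn+k^2(h-1)$, and Lemma \ref{upper} applies.
\end{proof}

The next proposition is the form of our result which corresponds to the theorems of Martens and Mumford.

\begin{prop}\label{mm}
Suppose that the Petri map is not injective at the general point of an irreducible subvariety $Z\subset\Pic^d(X)$ of codimension $c$. Then $c\geq3$, and $X$ has a map of some degree $k$ onto a curve of some genus $h$ with $k(1+\sqrt h)<40c+48$.
\end{prop}

\begin{proof}
Let $L_0\in Z$ be general and $l_i=h^i(L_0)$. Then $l_0,l_1\geq2$. The image of the Petri map annihilates the tangent space of $W^{l_0-1}_d\supset Z$ at $L_0$ \cite[Chapter IV]{ACGH}. Its dimension is at least $l_0+l_1-1$, as one sees from the orders of vanishing at a point. Thus $c\geq l_0+l_1-1\geq3$.

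Choose $m_1,m_2\geq0$ with $m_1-m_2=l_0-l_1=d-g+1$ and $m_1+m_2\in\{c,c+1\}$. Since $X$ generates its Jacobian, adding $X$ or $-X$ to a proper irreducible subvariety increases its dimension. Hence a general $L\in J$ can be written as $L_0(D'-D)$, with $L_0\in Z$ general and $D$, $D'$ effective of degrees $m_1$, $m_2$. Then $H^0(L_0)\subset V_D$ and $H^0(L_0^\vee)\subset U_{D'}$, and the Petri map of $L_0$ is a restriction of $\mu$. Now apply Proposition \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{petri}]
(i) Let $c$ be the codimension of a component of the closure of the set where injectivity fails. If $c\leq n+1$, Proposition \ref{mm} gives $n\geq2$ and $\gamma<40n+88<100n$, a contradiction.

(ii) We use the following facts \cite[Chapters IV, VII]{ACGH}, \cite{FL}. Let $c_0=(r+1)(g-d+r)$. Every component of $W^r_d$ has codimension at most $c_0$, and $W^r_d$ is Cohen--Macaulay if equality always holds. It is non-empty and connected if $c_0<g$. Near a point where the Petri map is injective, it is the inverse image of a generic determinantal variety under a submersion, and so is normal of codimension $c_0$.

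Here $c_0\leq n<g$. By (i), the points where the Petri map is not injective have codimension at least two in each component. So $W^r_d$ is Cohen--Macaulay of codimension $c_0$, and normal by Serre's criterion. Being connected, it is irreducible.
\end{proof}

\section{Differential Equations of $\wp$-Functions}
We recall Sato's description of the KP-hierarchy \cite{S,DJKM}. The tau functions of $u=(u_1,u_2,\dots)$ with $\tau(0)=1$ are the series $\sum\xi_\lambda{\sf s}_\lambda(u)$ in Schur functions for which $\xi_\lambda$ is the Giambelli determinant in the coefficients $\xi_{ij}$ of the hooks $(i|j)$. The $\xi_{ij}$, $i,j\geq0$, are arbitrary. With $[x]=(x,x^2/2,x^3/3,\dots)$,
\begin{equation}\label{hook}
\frac{\tau([x]-[y])}{x-y}=\frac1{x-y}+\sum_{i,j\geq0}(-1)^j\xi_{ij}x^iy^j.
\end{equation}
Give $\xi_{ij}$ the weight $i+j+1$. Then
\[
\ell_{ij}=\frac{\partial^{i+1}\log\tau}{\partial u_1^i\partial u_j}(0),\qquad i\geq0,\ j\geq1,
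\]
is a homogeneous polynomial of weight $i+j$ in the $\xi$'s.

\begin{lemma}\label{coord}
The $\ell_{ij}$ of weight at most $n$ freely generate the polynomial ring in the $\xi_{ij}$ of weight at most $n$. Every derivative of $\log\tau$ at $0$ of order at least two is a homogeneous polynomial in the $\ell_{ij}$ with $i\geq1$.
\end{lemma}

\begin{proof}
The coefficient of $\xi_{ab}$ in the linear part of $\ell_{ij}$ is the value of the character $(a|b)$ of the symmetric group on the cycle type $(j,1^i)$. By Frobenius' formula, the substitution $\xi_{ab}\mapsto x^a(-y)^b$ turns this linear part into $(x-y)^{i-1}(x^j-y^j)$. For fixed $i+j$ these polynomials vanish to distinct orders along $x=y$, so they are linearly independent. Since there are equally many $\ell$'s and $\xi$'s in each weight, the first claim follows. Multiplying $\tau$ by $\exp(\sum c_ju_j)$ shifts the $\ell_{0j}$ arbitrarily and changes no derivative of $\log\tau$ of higher order. This gives the second claim.
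\end{proof}

The tau functions of $X$ are \cite{Kr,N3}
\begin{equation}\label{tau}
\tau(u)=\exp\Big(\sum c_ju_j+\frac12\sum\omega_{ij}u_iu_j\Big)\,
\frac{\theta(e+\sum_ju_j{\bf v}_j)}{\theta(e)},
\end{equation}
where ${\bf v}_j=(v_{1j},\dots,v_{gj})$ and the $c_j$ are arbitrary. The constants $\omega_{ij}$ are defined, in the coordinate $z$, by
\[
\partial_x\partial_y\log E(x,y)=(x-y)^{-2}+\sum\omega_{ij}x^{i-1}y^{j-1}.
\]
For (\ref{tau}) and $i\geq1$, $\ell_{ij}+\wp_{1^ij}(e)$ is a constant. The left hand side of (\ref{hook}) equals $\exp(c(x)-c(y))S(x,y)$, where $c(x)=\sum c_jx^j/j$.

\begin{lemma}\label{rank}
The rank of the differential of the map
\[
(e,c_1,\dots,c_{2n-1})\longmapsto(\xi_{ij})_{0\leq i,j<n}
\]
equals the rank of (\ref{mu}) for $D=D'=n\infty$.
\end{lemma}

\begin{proof}
For $a\neq\infty$ consider the tangent vector which acts as $\delta_a$ on $e$ and varies $c(x)$ by $\zeta_a(x)-\zeta_a(\infty)$. As functions of $a$, its components are the holomorphic forms $-v_l$ and forms with poles of orders $2,\dots,2n$ at $\infty$. They are linearly independent, so these vectors span the tangent space. By Lemma \ref{der} (iii) the derivative of (\ref{hook}) along this vector is
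\[
\exp(c(x))S(x,a)\cdot\exp(-c(y))S(a,y).
\]
The first $n$ Taylor coefficients of the two factors, as functions of $a$, are bases of $U_{n\infty}$ and $V_{n\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kp}]
(i) By Theorem \ref{main} (i) and Lemma \ref{rank}, the $\xi_{ij}$ with $i,j<n$ are algebraically independent functions of $(e,c)$. By Lemma \ref{coord} so are the functions (\ref{free}). The same lemma expresses every $\wp$-function of weight $w\leq n$ as a polynomial of weight at most $w$ in (\ref{free}), by an identity valid for all tau functions. Hence there are no relations besides the consequences of these identities. The character formula follows, since (\ref{free}) contains $j-1$ functions of weight $j\leq n$.

(ii) Take a map with $k(1+\sqrt h)=\gamma$. From $n\geq5\gamma$ we get $n(n-1-4k)\geq25k^2h$, and hence $n(n-1)/2>2kn+k^2(h-1)$. By Lemmas \ref{upper} and \ref{rank} the differentials of the functions (\ref{free}) are linearly dependent. These are rational functions on $J$, so they are algebraically dependent. For arbitrary tau functions the $\ell_{ij}$ satisfy no relation.
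\end{proof}

\section{Cohomology in Low Degrees}
We combine Theorem \ref{petri} with the Lefschetz theorem of Fulton and Lazarsfeld. For related uses of that theorem and of small resolutions see \cite{De,BB,FF}.

Let $B$ be a reduced divisor of large degree $N$ and ${\cal L}$ a Poincar\'e bundle on $X\times J$, normalized at a point of $X$. Let ${\cal F}$ and ${\cal G}$ be the direct images on $J$ of ${\cal L}(B)$ and ${\cal L}(B)|_B$. They have rank $N$, and the evaluation map $\sigma:{\cal F}\to{\cal G}$ has kernel $H^0(L)$ and cokernel $H^1(L)$ at $L$. It is known that
\[
\ch\,{\cal F}=N-[\Theta],\qquad\ch\,{\cal G}=N,
\]
and that ${\cal H}={\cal H}om({\cal F},{\cal G})$ is ample \cite[Chapter VII]{ACGH}.

Let ${\bf G}_a$ be the Grassmann bundle of $a$-dimensional subspaces of ${\cal F}$, and $Z_a\subset{\bf G}_a$ the set of subspaces annihilated by $\sigma$. By \cite[\S1]{FL}, the ampleness of ${\cal H}$ implies $H^i({\bf G}_a\backslash Z_a)=0$ for $i\geq g+a(2N-a)$. Since $\dim{\bf G}_a=g+a(N-a)$, Lefschetz duality gives
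\begin{equation}\label{FL}
H^i({\bf G}_a,Z_a)=0,\qquad i\leq g-a^2.
\end{equation}

We regard $\sigma$ as a map from $J$ to the total space ${\cal H}$. Let $\iota:{\cal I}\to{\cal H}$ be the open subset of isomorphisms, so that $\sigma^{-1}({\cal I})=J\backslash\Theta$. Put ${\cal C}=R\iota_*\C$. We refer to \cite{BBD} for perverse sheaves.

\begin{lemma}\label{iso1}
For $i<g$ we have $H^i(J,\sigma^*{\cal C})\simeq H^i({\cal I})\simeq\oplus_j{\cal W}^{i-j}\otimes\Lambda^j$.
\end{lemma}

\begin{proof}
As $\iota$ is affine, ${\cal C}[\dim{\cal H}]$ is perverse. It is induced from a $GL_N\times GL_N$-equivariant perverse sheaf on the space of matrices, where all stabilizers are connected. So its composition factors are the intersection complexes, with constant coefficients, of the loci of corank at least $a$. Such a locus has codimension $a^2$. It is resolved by the vector bundle over ${\bf G}_a$ consisting of the homomorphisms which annihilate the subspace. This resolution $\rho_a$ is small, since $2a(b-a)<b^2-a^2$ for $b>a$. Thus ${\cal C}$ is an iterated extension of the complexes $R\rho_{a*}\C[-a^2]$. The $i$-th cohomology of the pair $({\cal H},\sigma(J))$ with coefficients in this complex is $H^{i-a^2}({\bf G}_a,Z_a)$. It vanishes for $i\leq g$ by (\ref{FL}), which gives the first isomorphism.

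The fibration ${\cal I}\to J$ is a pull-back of the diagonal $BGL_N\to BGL_N\times BGL_N$, and $J$ is a torus. Therefore $H^*({\cal I})$ is the cohomology of
\[
H^*(J)\otimes\wedge(\eta_1,\eta_3,\dots,\eta_{2N-1}),\qquad
d\eta_{2l-1}=\ch_l{\cal G}-\ch_l{\cal F}.
\]
Here $d\eta_1=[\Theta]$ and the other generators are closed. Multiplication by $[\Theta]$ is injective on $H^j(J)$ for $j<g$, which gives the second isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}]
Let ${\cal C}'$ be the derived direct image of $\C$ from $J\backslash\Theta$ to $J$. Let $Z\subset J$ be the closed subset of Theorem \ref{petri} (i) for $d=g-1$. Outside $Z$ the section $\sigma$ is transversal to the strata of constant rank. So the base change map $\sigma^*{\cal C}\to{\cal C}'$ is an isomorphism on $J\backslash Z$.

The complex ${\cal C}'[g]$ is perverse. Restriction to a principal divisor sends ${}^pD^{\geq0}$ to ${}^pD^{\geq-1}$, and $\sigma(J)$ is locally defined by $N^2$ equations. Hence $\sigma^*{\cal C}[g]\in{}^pD^{\geq0}$ as well. It follows that, for both ${\cal C}'$ and $\sigma^*{\cal C}$, the cohomology with supports in $Z$ vanishes in degrees less than ${\rm codim}\,Z$. As ${\rm codim}\,Z\geq n+2$, for $i\leq n$ we get
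\[
H^i(J,\sigma^*{\cal C})\simeq H^i(J\backslash Z,{\cal C}')\simeq H^i(J,{\cal C}')=H^i(J\backslash\Theta,\C).
\]
Since $n<g$, Lemma \ref{iso1} completes the proof.
\end{proof}

\section{Concluding Remarks}
We have not tried to optimize the constant $100$, and the results are of interest for curves of large genus. Apart from the constants, Theorems \ref{main} and \ref{kp} are sharp for every curve.

For Theorem \ref{petri} less is proved. Let $k=\gon X$ and $2k\leq g+1$. Adding base points to a pencil of degree $k$ gives a subvariety of $W^1_{g-k+1}$ of codimension $2k-1$ in $\Pic^{g-k+1}(X)$, while the expected codimension is $2k$. So the range in Theorem \ref{petri} has the correct order when $\gamma$ is comparable with $k$, for example when $J$ is simple and $k\leq\sqrt g$. We do not know whether $\gamma$ can be replaced there by a constant multiple of the gonality for all curves.

Lemma \ref{trans} was suggested by the action of $\mathfrak{gl}(\infty)$ on tau functions \cite{DJKM}. The value of a relation at $(p,q)$ may be thought of as the pairing of a conormal vector of the Jacobian with the vertex operator at $(p,q)$. Transitivity then reflects the commutation relation of matrix units. A similar argument may apply to Prym varieties and the BKP-hierarchy.

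Theorem \ref{coh} concerns the end of the ${\cal D}$-free resolution which is farthest from the generators. The top cohomology group of $J\backslash\Theta$ depends on all the singularities of $\Theta$ and is not determined here.

\begin{thebibliography}{99}
\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, {\it Geometry of Algebraic Curves I}, Springer, 1985.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, {\it Ast\'erisque} {\bf 100} (1982).

\bibitem{BB} P. Bressler and J.-L. Brylinski, On the singularities of theta divisors on Jacobians, {\it J. Algebraic Geom.} {\bf 7} (1998), 781-796.

\bibitem{Bu} N. Budur, Local structure of theta divisors and related loci of generic curves, {\it J. Singul.} {\bf 28} (2025), 181-196.

\bibitem{CN} K. Cho and A. Nakayashiki, Differential structure of abelian functions, {\it Int. J. Math.} {\bf 19} (2008), 145-171.

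\bibitem{CKM} M. Coppens, C. Keem and G. Martens, Primitive linear series on curves, {\it Manuscripta Math.} {\bf 77} (1992), 237-264.

\bibitem{DJKM} E. Date, M. Jimbo, M. Kashiwara and T. Miwa, Transformation groups for soliton equations, in {\it Nonlinear Integrable Systems}, World Scientific, 1983, 39-119.

\bibitem{De} O. Debarre, Th\'eor\`emes de Lefschetz pour les lieux de d\'eg\'en\'erescence, {\it Bull. Soc. Math. France} {\bf 128} (2000), 283-308.

\bibitem{F} J. Fay, {\it Theta Functions on Riemann Surfaces}, Lecture Notes in Math. {\bf 352}, Springer, 1973.

\bibitem{FF} C. Felisetti and C. Fontanari, Betti numbers of Brill--Noether varieties on a general curve, arXiv:2107.11109.

\bibitem{FL} W. Fulton and R. Lazarsfeld, On the connectedness of degeneracy loci and special divisors, {\it Acta Math.} {\bf 146} (1981), 271-283.

\bibitem{Gi} D. Gieseker, Stable curves and special divisors: Petri's conjecture, {\it Invent. Math.} {\bf 66} (1982), 251-275.

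\bibitem{GH} P. Griffiths and J. Harris, On the variety of special linear systems on a general algebraic curve, {\it Duke Math. J.} {\bf 47} (1980), 233-272.

\bibitem{JR} D. Jensen and D. Ranganathan, Brill--Noether theory for curves of a fixed gonality, {\it Forum Math. Pi} {\bf 9} (2021), e1.

\bibitem{Ke} C. Keem, On the variety of special linear systems on an algebraic curve, {\it Math. Ann.} {\bf 288} (1990), 309-322.

\bibitem{Kr} I. M. Krichever, Methods of algebraic geometry in the theory of non-linear equations, {\it Russian Math. Surveys} {\bf 32} (1977), 185-213.

\bibitem{La} R. Lazarsfeld, Brill--Noether--Petri without degenerations, {\it J. Differential Geom.} {\bf 23} (1986), 299-307.

\bibitem{Ma} H. H. Martens, On the varieties of special divisors on a curve, {\it J. Reine Angew. Math.} {\bf 227} (1967), 111-120.

\bibitem{MS} D. Martin and F. Smirnov, Problems with using separated variables for computing expectation values for higher ranks, arXiv:1506.08042.

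\bibitem{Mu} D. Mumford, Prym varieties I, in {\it Contributions to Analysis}, Academic Press, 1974, 325-350.

\bibitem{N1} A. Nakayashiki, On the cohomology of theta divisors of hyperelliptic Jacobians, {\it Contemp. Math.} {\bf 309} (2002), 177-183.

\bibitem{N2} A. Nakayashiki, On hyperelliptic abelian functions of genus 3, arXiv:0809.3303.

\bibitem{N3} A. Nakayashiki, Sigma function as a tau function, {\it Int. Math. Res. Not.} (2010), 373-394.

\bibitem{NS1} A. Nakayashiki and F. Smirnov, Cohomologies of affine hyperelliptic Jacobi varieties and integrable systems, {\it Comm. Math. Phys.} {\bf 217} (2001), 623-652.

\bibitem{NS2} A. Nakayashiki and F. Smirnov, Euler characteristics of theta divisors of Jacobians for spectral curves, {\it CRM Proc. Lecture Notes} {\bf 32} (2002), 239-246.

\bibitem{P} N. Pflueger, Brill--Noether varieties of $k$-gonal curves, {\it Adv. Math.} {\bf 312} (2017), 46-63.

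\bibitem{S} M. Sato and Y. Sato, Soliton equations as dynamical systems on infinite dimensional Grassmann manifold, in {\it Nonlinear Partial Differential Equations in Applied Science}, North-Holland, 1982, 259-271.
\end{thebibliography}
\end{document}
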